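\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\DC}{\mathrm{DC}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Sharp double exponential stability for generic real-analytic elliptic equilibrium points}}
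\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T(r)$ be the time during which all solutions starting within distance $r$ of an elliptic equilibrium of a real-analytic Hamiltonian remain within distance $2r$. For a generic Hamiltonian whose frequency is Diophantine with exponent $\tau$, Bounemoura, Fayad and Niederman bounded $\log\log T(r)$ from below by a multiple of $r^{-1/(\tau+1)}$. Under the same hypotheses we obtain a multiple of $r^{-2/(\tau+1)}|\log r|$, and we improve their estimate for every non-resonant frequency. The new bound is optimal. In $n\geq4$ degrees of freedom, and for each $\tau>n-1$, we construct an entire Hamiltonian that satisfies the hypotheses and for which $\log\log T(r)$ has exactly this order along a sequence of radii tending to zero.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the time that a solution needs in order to move away from a non-resonant elliptic equilibrium. Generically this time is at least doubly exponentially long when the frequency is Diophantine. We raise the known lower bound, and we show by a real-analytic example that the new bound cannot be raised further. We first describe the setting and the earlier results.

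\subsection{Stability of elliptic equilibrium points}

Let $n\geq2$ and $z=(x,y)\in\R^{2n}$. We write $z_j=(x_j,y_j)$, $I_j=(x_j^2+y_j^2)/2$ and $\|z\|=\max_j(|x_j|^2+|y_j|^2)^{1/2}$. We study the system $\dot x=\partial_yH$, $\dot y=-\partial_xH$ for a real-analytic Hamiltonian
\begin{equation}\label{H}
H(z)=\alpha\cdot I(z)+O(\|z\|^3).
\end{equation}
The vector $\alpha\in\R^n$ is always \emph{non-resonant}: $k\cdot\alpha\neq0$ for $k\in\Z^n\setminus\{0\}$. We write $\alpha\in\DC(\tau,\gamma)$ if $|k\cdot\alpha|\geq\gamma|k|^{-\tau}$ for all such $k$, where $|k|=|k_1|+\dots+|k_n|$.

The \emph{stability time} $T(r)=T_H(r)\in(0,+\infty]$ is the supremum of the numbers $T$ such that every solution with $\|z(0)\|\leq r$ satisfies $\|z(t)\|\leq2r$ for $|t|\leq T$.

\subsection{Effective stability}

For $\alpha\in\DC(\tau,\gamma)$, optimizing the order of the Birkhoff normal form gives $T(r)\geq\exp(Cr^{-1/(\tau+1)})$, see \cite{GDFGS89,DG96}. Morbidelli and Giorgilli \cite{MG95} observed, for invariant tori, that Nekhoroshev's theorem then yields a second exponential if the normal form is convex. Convexity was weakened in \cite{Bou11,Nie13}. Finally, Bounemoura, Fayad and Niederman \cite{BFN15,BFN20a,BFN20b} proved, under an open and dense condition of full measure on a finite jet of $H$, that
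\begin{equation}\label{old}
T(r)\geq\exp\left(cr^{-2}\exp\left(c'\Delta_\alpha(c''r^{-1})\right)\right),
\end{equation}
where $\Delta_\alpha(x)$ is the supremum of the $K\geq1$ such that $|k\cdot\alpha|\geq K/x$ for $0<|k|\leq K$. For $\alpha\in\DC(\tau,\gamma)$ this gives
\begin{equation}\label{oldD}
T(r)\geq\exp\exp\left(Cr^{-\frac1{\tau+1}}\right).
\end{equation}
To our knowledge these are the best bounds available. Question 2 of \cite{BFN15} asks whether they are essentially optimal.

\subsection{Instability and Arnold's conjecture}

Arnold conjectured that the origin is generically Lyapunov unstable if $n\geq3$ and the $\alpha_j$ do not all have the same sign. Smooth unstable examples are due to Douady \cite{Dou88}. The first real-analytic non-resonant examples are due to Fayad \cite{Fay23}; their normal forms are not steep. Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS26} showed that, for $n\geq5$, a non-degenerate integrable equilibrium with indefinite quadratic part can be made Lyapunov unstable by a real-analytic perturbation that preserves any given finite part of the normal form. Their theorems do not estimate the time of escape.

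For Diophantine Lagrangian tori, the simple exponential bound is optimal in the analytic class when no non-degeneracy is assumed \cite{FF22}, and the optimality of double exponential stability is known in Gevrey classes \cite{FS20}. We know of no earlier doubly exponential upper bound on $T(r)$ for a real-analytic equilibrium with steep normal form.

\subsection{Main results}

We use the following notation.

\begin{itemize}
\item $\cB_R$ is the ball $\{\|z\|<R\}$ in $\C^{2n}$ and $B_R$ is its real part. We assume that $H$ is holomorphic on $\cB_R$ and bounded there by $M$. For $I\in\C^n$, $|I|$ is the sup norm and $\|I\|$ is the Euclidean norm.

\item For each $m\geq2$, an analytic symplectic map tangent to the identity transforms $H$ into $\alpha\cdot I+h^m(I)+O(\|z\|^{2m+1})$. The Birkhoff polynomial $h^m$ has terms of degrees $2$ to $m$ and is unique. We put $K_0=n^2+4$ and $m_0=[K_0/2]$.

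\item Following \cite{BFN15}, a polynomial $P_0$ with terms of degrees $2$ to $m$ is \emph{stably steep} if there are $C,\delta>0$ such that every polynomial $P$ of this form close enough to $P_0$, and every subspace $\{0\}\neq\Lambda\subsetneq\R^n$, satisfy
\[
\max_{0\leq s'\leq s}\ \min_{v\in\Lambda,\ \|v\|=s'}\|\Pi_\Lambda\nabla P(v)\|>Cs^{m-1},\qquad0<s\leq\delta .
\]
Here $\Pi_\Lambda$ is the orthogonal projection onto $\Lambda$. A positive definite quadratic part is sufficient.

\item $\cN_n(\alpha)$ is the set of $K_0$-jets of Hamiltonians \eqref{H} for which $h^{m_0}$ is stably steep. It is open, dense and of full Lebesgue measure \cite[Theorem C]{BFN15}, and it is the set on which \eqref{old} was proved.

\item For $s>0$ we set
\[
K_\alpha(s)=\min\{|k|\ :\ k\in\Z^n,\ |k\cdot\alpha|<s|k|\}.
\]
This is the lowest order of a resonant hyperplane passing within distance $s$ of $\alpha$. From the definitions, $K_\alpha(s)\to\infty$ as $s\to0$, $K_\alpha(1/x)\geq\Delta_\alpha(x)$, and
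\begin{equation}\label{KD}
K_\alpha(s)\geq(\gamma/s)^{\frac1{\tau+1}}\quad\text{if }\alpha\in\DC(\tau,\gamma).
\end{equation}
Also $K_\alpha(s)=O(1/s)$: take $k_2=\lceil|\alpha_1|/s\rceil$, let $k_1$ be an integer nearest to $-k_2\alpha_2/\alpha_1$, and let the other components vanish.
\end{itemize}

Our first result strengthens \eqref{old} and \eqref{oldD} without any additional hypothesis.

\begin{Main}\label{A}
Let $H$ be as in \eqref{H}, with $\alpha$ non-resonant and with $K_0$-jet in $\cN_n(\alpha)$. There are $c>0$, depending only on $n$, and $C,r^*>0$, depending only on $n,R,M,\alpha$ and the $K_0$-jet, such that for $r\leq r^*$
\[
T(r)\geq\exp\exp\left(c\,K_\alpha(Cr^2)\,|\log r|\right).
\]
In particular, if $\alpha\in\DC(\tau,\gamma)$, then with $C'=c(\gamma/C)^{1/(\tau+1)}$,
\[
T(r)\geq\exp\exp\left(C'r^{-\frac2{\tau+1}}|\log r|\right).
\]
\end{Main}

\begin{remark}\label{rem}
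Without any assumption on the jet, the proof gives $T(r)\geq r^{-K_\alpha(Cr^2)/4}$ for small $r$. Thus $r^{-1/(\tau+1)}$ can be replaced by $r^{-2/(\tau+1)}|\log r|$ in the classical simple exponential estimate as well.
\end{remark}

Our second result shows that neither the exponent nor the logarithm can be improved.

\begin{Main}\label{B}
Let $n\geq4$ and $\tau>n-1$. There exist $\gamma>0$, $\alpha\in\DC(\tau,\gamma)$, a real entire Hamiltonian \eqref{H} with $K_0$-jet in $\cN_n(\alpha)$, a sequence $r_j\to0$ and constants $C',C''>0$ such that
\[
C'r_j^{-\frac2{\tau+1}}|\log r_j|\leq\log\log T(r_j)\leq C''r_j^{-\frac2{\tau+1}}|\log r_j| .
\]
For $n=3$ and $\tau>2$ the same holds with $T_{H_j}(r_j)$ in place of $T(r_j)$, where the $H_j$ have a common $K_0$-jet in $\cN_3(\alpha)$ and are uniformly bounded on every ball $\cB_R$.
\end{Main}

The constants of Theorem \ref{A} are the same for all the $H_j$, so that theorem is optimal for $n=3$ too. Theorem \ref{B} is a consequence of a more general upper bound. We write $a_j\asymp b_j$ if $a_j/b_j$ is bounded above and below by positive constants.

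\begin{Main}\label{C}
Let $n\geq3$ and let $\alpha$ be non-resonant with $\alpha_1,\alpha_2>0>\alpha_3$. Let $k^j\in\Z^2\times\{0\}$ be primitive vectors with $|k^j|\,|k^j\cdot\alpha|\to0$, and put $\rho_j=(|k^j\cdot\alpha|/|k^j|)^{1/2}$. After passing to a subsequence, there are radii $r_j\asymp\rho_j$ and real entire Hamiltonians
\[
H_j=\alpha\cdot I+\tfrac12\|I\|^2+O(\|z\|^{K_0+1})
\]
such that, for an absolute constant $C_0$,
\[
T_{H_j}(r_j)\leq\exp\exp\left(C_0|k^j|\,|\log r_j|\right).
\]
If $n\geq4$, all the $H_j$ can be taken equal. If $n=3$, they converge to $\alpha\cdot I+\frac12\|I\|^2$ uniformly on every ball $\cB_R$.
\end{Main}

\begin{proof}[Proof of Theorem \ref{B}]
Take $\alpha_1=1$. Let $\alpha_2>0$ have continued fraction convergents $p_j/q_j$ with $q_{j+1}\asymp q_j^\tau$. Then $k^j=(p_j,-q_j,0,\dots,0)$ satisfies $|k^j\cdot\alpha|\asymp|k^j|^{-\tau}$. By the best approximation property, the Diophantine inequality holds on $\Z^2\times\{0\}$ for small $\gamma$.

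Now choose $(\alpha_3,\dots,\alpha_n)\in[-2,-1]^{n-2}$. Let $k=(k',k'')\in\Z^2\times\Z^{n-2}$ with $k''\neq0$ and $2^i\leq|k|<2^{i+1}$. The choices for which $|k\cdot\alpha|<\gamma|k|^{-\tau}$ have measure $O(\gamma2^{-i\tau}/|k''|)$. For given $k''$, such choices exist for only $O(2^i|k''|)$ values of $k'$. The total excluded measure is therefore $O(\gamma\sum_i2^{i(n-1-\tau)})$, which is less than $1$ for small $\gamma$. So we can arrange that $\alpha\in\DC(\tau,\gamma)$.

Theorem \ref{C} applies, with $|k^j|\asymp r_j^{-2/(\tau+1)}$, and gives the upper bound. Since $h^{m_0}=\frac12\|I\|^2$ is stably steep, Theorem \ref{A} gives the lower bound.
\end{proof}

Theorems \ref{A} and \ref{C} both rest on one normal form. We use the complex coordinates $\xi_j=(x_j-iy_j)/\sqrt2$ and $\eta_j=(x_j+iy_j)/\sqrt2$. Thus $I_j=\xi_j\eta_j$, and $\xi_j=\sqrt{I_j}\,e^{i\theta_j}$ in action-angle variables. A holomorphic function or map is called real if it is real for real $(x,y)$. A function is called \emph{even} if it is invariant under $(x,y)\mapsto(x,-y)$.

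\begin{Main}\label{D}
Let $\rho>0$ be small enough in terms of $n$, let $\rho^{1/2}\leq\sigma\leq\rho^{-1}$, and let $K$ be an integer with $1\leq K\leq\rho^{-3}$. Put
\[
W=\{\,|\xi_j|<\sigma,\ |\eta_j|<\sigma,\ |I_j|<\rho^2,\ 1\leq j\leq n\,\}.
\]
Let $h(I)$ be real and holomorphic on $\{|I|<4\rho^2\}$, with $|k\cdot\nabla h|\geq\rho^3$ there for $0<|k|<K$. Let $f$ be real and holomorphic on $2W$, with $|f|\leq\varepsilon\leq\rho^{6n+24}$. Then there is a real holomorphic symplectic embedding $\Phi:W\to2W$ with $\|\Phi-\mathrm{Id}\|\leq\varepsilon^{1/2}$ such that
\[
(h+f)\circ\Phi=h(I)+g(I)+f_*,
\]
where $|g|\leq\varepsilon^{1/2}$ on $\{|I|<\rho^2\}$ and
\[
|f_*|\leq(2n\rho/\sigma)^K\quad\text{on the polydisc }\{|\xi_j|<\rho,\ |\eta_j|<\rho\}\supset\cB_\rho .
\]
If $f$ is even, then $\Phi$ commutes with $(x,y)\mapsto(x,-y)$.
\end{Main}

\subsection{Comments, open questions and prospects}

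On a ball of radius $r$ the frequencies vary by $O(r^2)$, which accounts for the exponent $2/(\tau+1)$. This exponent agrees with the estimates for Lagrangian tori, where distance is measured in the actions. For $n=2$ and $\tau=1$ it also agrees with the optimal order of truncation observed in \cite{EGC04}. The logarithm appears because a harmonic of order $K$ vanishes to order $K$ at the origin, and so has size about $r^K$ rather than $e^{-K}$. The domain $W$ keeps track of this: it is narrow in the actions and much wider in each coordinate. Domains of this shape were used by Krikorian \cite{Kri22} for planar maps. The iteration that proves Theorem \ref{D} is the usual one, as in \cite{Pos93}.

The proof of Theorem \ref{C} implements Arnold's mechanism \cite{Arn64}. Using a conserved action as a parameter is an idea of \cite{Fay23}. The closest work is \cite{FPSS26}, where one also creates a resonance, then splits its separatrices by a parametric transversality argument going back to \cite{Zeh73}, and then adds a coupling that produces drift in the manner of \cite{Moe02,GT17}. What we add is a quantitative version of each step, strong enough to match Theorem \ref{A}. We also use Theorem \ref{D} with $\sigma>1$ in place of a second conserved action, which is why $n=4$ suffices. Unlike \cite{FPSS26}, we do not prove Lyapunov instability: our orbits go only from distance $r_j$ to distance $2r_j$.

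The following questions are not settled here.

\begin{question}
Is Theorem \ref{A} optimal for $\tau=n-1$, or for almost every $\alpha$ with components of both signs?
\end{question}

For $n\geq4$ and almost every such $\alpha$, Theorem \ref{C} applies after reordering the coordinates and possibly changing $H$ into $-H$. It gives an example with $\log\log T(r_j)\leq r_j^{-1}|\log r_j|$. So two exponentials is the right number, but the exponent is not determined.

\begin{question}
Does Theorem \ref{B} hold with a single Hamiltonian when $n=3$?
\end{question}

\section{Normal form and double exponential stability}

In this section we prove Theorems \ref{D} and \ref{A}.

\subsection{Proof of the normal form}

The domain $W$ is invariant under the rotations $(\xi_j,\eta_j)\mapsto(e^{i\theta_j}\xi_j,e^{-i\theta_j}\eta_j)$. A holomorphic function $F$ on a dilate of $W$ is the sum of its harmonics $F_k$, $k\in\Z^n$, where $F_k$ collects the monomials $\xi^a\eta^b$ with $a-b=k$. Averaging over the rotations shows that $\sup|F_k|\leq\sup|F|$. Moreover $\{F_k,h\}=i(k\cdot\nabla h)F_k$. Let $F^<$ be the sum of the $F_k$ with $0<|k|<K$. The number of these harmonics, plus one, is at most $B=\rho^{-3n-1}$.

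For $0<t<t'$, changing each coordinate of a point of $tW$ by at most $(t'-t)\rho^2/\sigma$ gives a point of $t'W$. Indeed, each $|I_j|$ stays below
\[
t^2\rho^2+2t(t'-t)\rho^2+(t'-t)^2\rho^2=t'^2\rho^2 .
\]
Put $W_s=(2-\frac s{2K})W$ for $0\leq s\leq2K$. Since $\rho^2/(6K\sigma)\geq\rho^7$, the set $W_s$ contains the $\rho^7$-neighborhood of $W_{s+1/3}$ for the sup norm in $(\xi,\eta)$.

We construct symplectic embeddings $\Phi^{(\ell)}:W_\ell\to2W$, for $\ell=0,\dots,2K$, such that
\[
(h+f)\circ\Phi^{(\ell)}=h+g^{(\ell)}+f^{(\ell)},\qquad(g^{(\ell)})^<=0,\qquad|f^{(\ell)}|\leq\rho^\ell\varepsilon,\qquad|g^{(\ell)}|\leq B\varepsilon\sum_{m<\ell}\rho^m
\]
on $W_\ell$. We start from $\Phi^{(0)}=\mathrm{Id}$, $g^{(0)}=0$, $f^{(0)}=f$. At step $\ell$ put
\[
\chi=\sum_{0<|k|<K}\frac{f^{(\ell)}_k}{i\,k\cdot\nabla h}.
\]
Then $\{h,\chi\}=-(f^{(\ell)})^<$ and $|\chi|\leq B\rho^{\ell-3}\varepsilon$. By Cauchy's inequality, the components of $X_\chi$ are at most $\rho^{\ell-3n-11}\varepsilon\leq\rho^7$ on $W_{\ell+1/3}$. Hence the flow $X^t_\chi$ maps $W_{\ell+1}$ into $W_{\ell+2/3}$ for $0\leq t\leq1$.

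Set $\Phi^{(\ell+1)}=\Phi^{(\ell)}\circ X_\chi^1$ and $g^{(\ell+1)}=g^{(\ell)}+f^{(\ell)}-(f^{(\ell)})^<$. Taylor's formula gives
\[
f^{(\ell+1)}=\int_0^1\{g^{(\ell)}+f^{(\ell)}-(1-t)(f^{(\ell)})^<,\chi\}\circ X^t_\chi\,dt .
\]
Therefore
\[
|f^{(\ell+1)}|\leq2n\rho^{-14}\cdot4B\varepsilon\cdot B\rho^{\ell-3}\varepsilon\leq8n\rho^{\ell+5}\varepsilon\leq\rho^{\ell+1}\varepsilon,
\]
which completes the induction.

Let $\Phi=\Phi^{(2K)}$. Summing the displacements gives $\|\Phi-\mathrm{Id}\|\leq\rho^{-3n-12}\varepsilon\leq\varepsilon^{1/2}$. Let $g$ be the harmonic $k=0$ of $g^{(2K)}$. It is a holomorphic function of $I$ on $\{|I|<\rho^2\}$, and $|g|\leq2B\varepsilon\leq\varepsilon^{1/2}$.

It remains to bound $f_*=(g^{(2K)}-g)+f^{(2K)}$. Take a point of the polydisc of radius $\rho$ and $k\in\Z^n$. Multiply $\xi_j$ by $(\sigma/\rho)^{\operatorname{sign}k_j}$ and divide $\eta_j$ by the same number. The new point lies in $W$, and a harmonic of index $k$ is multiplied by $(\sigma/\rho)^{|k|}$. Hence $|g^{(2K)}_k|\leq2B\varepsilon(\rho/\sigma)^{|k|}$ on the polydisc. At most $(2n)^m$ vectors have $|k|=m$, and $\rho^2\leq\rho/\sigma\leq\rho^{1/2}$. So
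\[
|f_*|\leq2B\varepsilon\sum_{m\geq K}(2n\rho/\sigma)^m+\rho^{2K}\varepsilon\leq(2n\rho/\sigma)^K .
\]
All the functions $\chi$ are real. If $f^{(\ell)}$ is even, then $\chi$ changes sign under the anti-symplectic map $(x,y)\mapsto(x,-y)$, so its flow commutes with this map. The last assertion follows by induction. \qed

\subsection{From the normal form to double exponential stability}

We need the Nekhoroshev theorem for steep elliptic equilibria. Let $\mathcal D_\rho=\{I\in\C^n:|I|<\rho^2/2\}$ and $D_\rho=\mathcal D_\rho\cap\R^n$. A function $h$ is \emph{$(\rho,\kappa,C,\delta,p)$-steep} if $\|\nabla h\|\geq\kappa$ on $D_\rho$ and if, for $I\in D_\rho$, $\{0\}\neq\Lambda\subsetneq\R^n$ and $0<s\leq\delta$,
\[
\max_{0\leq s'\leq s}\ \min_{I'\in(I+\Lambda)\cap D_\rho,\ \|I'-I\|=s'}\|\Pi_\Lambda(\nabla h(I')-\nabla h(I))\|>Cs^p .
\]

\begin{theorem}[{\cite[Theorem D]{BFN15}, \cite{BFN20b}}]\label{nek}
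Let $h$ and $f$ be real and holomorphic on $\mathcal D_\rho$ and $\cB_\rho$ respectively, with $\|\nabla h\|\leq E$, $\|\nabla^2h\|\leq F$ and $\|X_f\|\leq\varepsilon$ there. Assume that $h$ is $(\rho,\kappa,C,\delta,p)$-steep, and put $a=1+p+\dots+p^{n-1}$. There are $\rho^*,c_1,c_2>0$, depending only on $n,E,F,\kappa,C,p$, with the following property. If $\rho\leq\rho^*$ and $\rho\varepsilon\leq c_1\min\{\delta^{2na},\rho^{4na}\}$, then the solutions of $h(I)+f$ starting in $B_{\rho/2}$ satisfy
\[
|I(z(t))-I(z(0))|\leq c_2(\rho\varepsilon)^{\frac1{2na}}\quad\text{for }|t|\leq\exp\left((\rho\varepsilon)^{-\frac1{2na}}\right).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A} and Remark \ref{rem}]
Fix $m=\max\{6n+24,4m_0+6\}$. Let $\Phi_0=\mathrm{Id}+O(\|z\|^2)$ be a Birkhoff transformation with
\[
H\circ\Phi_0=h(I)+f,\qquad h=\alpha\cdot I+h^m,\qquad f=O(\|z\|^{2m+1}).
\]
As $m$ depends only on $n$, the domain of $\Phi_0$ and the implied constants depend only on $n,R,M,\alpha$. So does a constant $F_0$ such that $|\nabla h(I)-\alpha|\leq F_0|I|$ near $0$.

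For small $r$ put
\[
\rho=8r,\qquad\sigma=\rho^{1/2},\qquad K=K_\alpha\left((4F_0+1)\rho^2\right).
\]
Then $K\leq\rho^{-3}$, and $K\to\infty$ as $r\to0$. For $0<|k|<K$ and $|I|<4\rho^2$ we have $|k\cdot\nabla h(I)|\geq\rho^2|k|$. On $2W$ we have $|f|=O(\rho^{m+1/2})\leq\rho^m$. Theorem \ref{D} gives
\[
H\circ\Phi_0\circ\Phi=h_*(I)+f_*,\qquad h_*=h+g,\qquad|g|\leq\rho^{m/2},
\]
and by Cauchy's inequality, for small $r$,
\begin{equation}\label{rest}
\|X_{f_*}\|=O\left(\rho^{-1}(2n\rho^{1/2})^K\right)\leq r^{K/3}\quad\text{on }\cB_{4r}.
\end{equation}
The map $\Phi_0\circ\Phi$ is $O(r^2)$-close to the identity on $B_{8r}$. So a solution with $\|z(0)\|\leq r$ stays in $B_{2r}$ as long as the actions, in the new coordinates, have changed by at most $r^3$. By \eqref{rest} this is the case for $|t|\leq r^{-K/4}$, which proves Remark \ref{rem}.

Now assume that $h^{m_0}$ is stably steep, with constants $C_s$ and $\delta_s$. We check that $h_*$ is steep, as in \cite[Theorem 2.2]{BFN15}. On $\mathcal D_\rho$, the derivatives of $g$ of order at most $m_0+1$ are $O(\rho^{m/2-2m_0-2})=O(\rho)$. Hence those of $h_*$ are bounded independently of $r$, and $\|\nabla h_*\|\geq\|\alpha\|/2$. For $I\in D_{4r}$, let $P_I$ be the sum of the terms of degrees $2$ to $m_0$ in the Taylor expansion of $h_*$ at $I$. Then $P_I\to h^{m_0}$ uniformly as $r\to0$, so $P_I$ satisfies the inequality that defines stable steepness. For $\|v\|\leq s\leq r^2\leq\delta_s$ and $r$ small,
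\[
\|\nabla h_*(I+v)-\nabla h_*(I)-\nabla P_I(v)\|=O(s^{m_0})\leq\tfrac12C_ss^{m_0-1}.
\]
Thus $h_*$ is $(4r,\|\alpha\|/2,C_s/2,r^2,m_0-1)$-steep.

Apply Theorem \ref{nek} with radius $4r$ and $\varepsilon=r^{K/3}$. Its smallness conditions hold because $K\to\infty$. The actions change by at most $c_2r^{K/(6na)}\leq r^3$ for $|t|\leq\exp(r^{-K/(6na)})$. This is the first estimate of Theorem \ref{A}, with $c=1/(6na)$ and $C=64(4F_0+1)$. The second follows from \eqref{KD}.
\end{proof}

\section{Diffusion in doubly exponential time}

In this section we prove Theorem \ref{C}. Put $L=\max\{100,K_0\}$ and $h(I)=\alpha\cdot I+\frac12\|I\|^2$. We use the same letter $h$ for the restrictions to the first two or three actions. Given a real even function $P(z_1,z_2)$, a complex-valued function $Q(z_1,z_2)$ and $\nu>0$, consider the Hamiltonian with three degrees of freedom
\[
H^{P,Q}_\nu=h(I_1,I_2,I_3)+I_1^L\left(P+\nu\re(\xi_3Q)\right).
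\]
The theorem will follow by iterating the next statement, in which $\alpha$, $k^j$ and $\rho_j$ are as in Theorem \ref{C}.

\begin{proposition}\label{scale}
Let $P$ be a real even polynomial, $Q$ a complex polynomial, $R\geq1$ and $\varepsilon>0$. For every large enough $j$ there are $r\asymp\rho_j$, $0<\nu<r^3$, a real even polynomial $P'$ and a complex polynomial $Q'$ such that:
\begin{itemize}
\item[(1)] $|P'-P|+|Q'-Q|\leq\varepsilon$ on $\cB_R$;
\item[(2)] some solution of $H^{P',Q'}_\nu$ goes from $\{\|z\|<r\}$ to $\{\|z\|>2r\}$, without leaving $B_{1/2}$, in time at most $\exp(r^{-C_0|k^j|})$.
\end{itemize}
The constants in $r\asymp\rho_j$ depend only on $\alpha$, and $C_0$ is absolute.
\end{proposition}

\subsection{Heuristic description and plan of the proof}

The resonance $k^j$ passes at distance about $\rho_j^2$ from the origin in action space. In \S\ref{s32} we average out the given polynomial $P$ and add a monomial of harmonic $k^j$, of size at least $\rho_j^{2|k^j|}$. In \S\ref{s33} the first two degrees of freedom become a periodically forced pendulum, with two symmetric homoclinic orbits for each value of $I_3$.

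We cannot compute the splitting along these orbits, nor the change of $I_3$ that the coupling produces along them, because both depend on $P$ and $Q$. In \S\ref{s34} and \S\ref{s35} we show instead that a small change of $P$ and $Q$ bounds both from below by $\exp(-\rho_j^{-C|k^j|})$. The parameter $\nu$ is then taken much smaller still, but of the same form.

In \S\ref{s36} and \S\ref{s37} we build an orbit that makes many homoclinic excursions. Before each of them it waits near the hyperbolic orbit until the angle $\theta_3$ is such that $I_3$ will increase. Since only the order of $\log\log T$ matters, Gronwall's inequality is accurate enough to control each excursion. This description is not used in the proof.

\medskip
\noindent\textbf{Conventions.} Write $k=k^j\in\Z^2$, $K=|k|$, $\rho=\rho_j$ and
\[
N=\rho^{-K}.
\]
Then $K\to\infty$ and $K\rho\to0$. All assertions are made for $j$ large enough in terms of $n,\alpha,P,Q,R,\varepsilon$. The constants $C$, and those in $O(\cdot)$ and $\asymp$, depend only on $n$ and $\alpha$. The symbol $o(1)$ refers to $j\to\infty$ and is uniform in the other variables. The symbols
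\[
\cP\ \text{ and }\ \cE\quad\text{stand for}\quad N^c\ \text{ and }\ \exp(N^c),
\]
where $c>0$ is an absolute constant that may change at each occurrence. Any fixed power of $1/\rho$, and any constant depending on the data, is at most $N^{1/100}$ for large $j$.

\subsection{Use of the normal form}\label{s32}

Here $I=(I_1,I_2)$, $\bar\alpha=(\alpha_1,\alpha_2)$, $J=I_3$ and $\theta=\theta_3$. Changing the sign of $k$ if necessary, we have $k_1>0>k_2$. Put $v=(-k_2,k_1)$. Then $v_1\asymp v_2\asymp K$, and $\bar\alpha=\Omega_0v+O(\rho^2)$ with $\Omega_0\asymp1/K$. Choose $l\in\Z^2$ with $l\cdot v=1$ and $|l|\leq K$, so that $(k,l)$ is a basis of $\Z^2$.

Let $D$ and $D'$ be large constants, to be fixed shortly in terms of $\alpha$. Put
\[
\bar\rho=D'\rho,\qquad\kappa=1/(1+\deg P),\qquad\sigma=\bar\rho^{-\kappa},
\]
with $\deg0=0$. We apply Theorem \ref{D} in two degrees of freedom to $h+I_1^LP$, with radius $\bar\rho$. If $m\in\Z^2$ and $0<|m|<K$, then $m$ is not parallel to the primitive vector $k$, so $|m\cdot v|\geq1$. As $K^2\rho^2\to0$, it follows that $|m\cdot(\bar\alpha+I)|\geq\Omega_0/2\geq\bar\rho^3$ for $|I|<4\bar\rho^2$. On $2W$, $|I_1^LP|$ is at most a constant depending on $P$ times $\bar\rho^{2L-1}$, hence at most $\bar\rho^L$. We obtain a map $\Phi$ that commutes with $y\mapsto-y$ and satisfies
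\begin{equation}\label{nf2}
(h+I_1^LP)\circ\Phi=h_*(I)+f_*,\qquad\|\Phi-\mathrm{Id}\|,\ |h_*-h|\leq\bar\rho^{50},\qquad|f_*|\leq(4\bar\rho^{1+\kappa})^K .
\end{equation}

For $D\rho^2\leq J\leq200D\rho^2$, consider the equations
\[
K^{-1}k\cdot\nabla h_*(I)=0,\qquad h_*(I)+\alpha_3J+J^2/2=0 .
\]
Their Jacobian in $I$ is $o(1)$-close to the matrix with rows $k/K$ and $\bar\alpha$, whose inverse is bounded. So they have a solution $I^*(J)$ with
\[
I^*(J)=Je+O(\rho^2),\qquad dI^*/dJ=e+o(1),\qquad e=(e_1,e_2)=|\alpha_3|\bar\alpha/\|\bar\alpha\|^2,
\]
where the constant in $O(\rho^2)$ does not depend on $D$ or $D'$. Fix $D$ so that each component of $I^*(J)$ is within one percent of that of $Je$. Then fix $D'$ so that $|I^*(J)|\leq\bar\rho^2/100$.

Along this curve $\nabla h_*=\Omega(J)v$, with $\Omega\asymp1/K$. Put
\[
\beta(J)=\frac{\alpha_3+J}{\Omega(J)}=\frac{v_1(\alpha_3+J)}{\partial_1h_*(I^*(J))}.
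\]
Since $\alpha_3<0<e_1$, we have $\beta'(J)\asymp K$. The total variation of $\beta$ is thus $O(K\rho^2)=o(1)$, and its values on $[D\rho^2,10D\rho^2]$ and on $[20D\rho^2,200D\rho^2]$ are separated by at least $K\rho^2/C$. So on one of these two intervals, which we call $\cJ=[J_-,10J_-]$,
\begin{equation}\label{beta}
\dist(2\beta(J),\Z)\geq2\rho^2 .
\end{equation}
We define $r$ by $r^2=4\bar eJ_-$, where $\bar e=\max\{1,e_1,e_2\}$.

Now put
\[
P_1=P+\rho^{\kappa K/2}\re\left(\xi_1^{k_1}\eta_2^{-k_2}\right).
\]
This polynomial is even, and $|P_1-P|\leq\varepsilon/3$ on $\cB_R$ for large $j$. Introduce the symplectic coordinates $(q,p,t,A)$ by
\[
q=k_1\theta_1+k_2\theta_2,\qquad t=l_1\theta_1+l_2\theta_2,\qquad I=pk+Al .
\]
Consider the region where $I$ is within $\rho^3$ of $I^*(\cJ)$, $|\im q|<\rho$ and $t$ is real. There $|\im\theta_1|,|\im\theta_2|\leq K\rho<1$. So $|\xi_i|$ and $|\eta_i|$ lie between $\rho/C$ and $\bar\rho/2$, and $\Phi$ multiplies each of $\xi_i,\eta_i$ by $1+O(\rho^{49})$. The function
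\[
U(I)=\rho^{\kappa K/2}I_1^{L+k_1/2}I_2^{-k_2/2}
\]
satisfies $N^{-2}\leq|U|\leq N^{-1}$. By \eqref{nf2}, $|f_*/U|\leq(C\rho^{\kappa/2})^K(C\rho^{-2})^L\leq\rho^{48}$. Therefore, on this region,
\begin{equation}\label{Hp}
H':=(h+I_1^LP_1)\circ\Phi=h_*(I)+U(I)\left(\cos q+O(\rho^{40})\right).
\end{equation}

\subsection{Reduction to a forced pendulum}\label{s33}

Fix $J_0\in\cJ$, and write $I^*(J_0)=p^*k+A^*l$ and $\Omega=\Omega(J_0)$. Define $\lambda,\mu>0$ by
\[
\lambda\mu=U(I^*(J_0))/\Omega,\qquad\lambda/\mu=k\cdot\nabla^2h_*(I^*(J_0))k/\Omega\asymp K^3 .
\]
Then $N^{-2}\leq\lambda,\mu\leq N^{-1/3}$. Put $w=(q,p)$, and let $\cU(J_0)$ be the domain
\[
|\im q|<\rho,\qquad|p-p^*|<4\mu,\qquad|J-J_0|<N^{-5},\qquad|\im\theta|<1,\qquad t\in\R .
\]

Since $\partial_Ah_*=\Omega\geq\rho$ at $I^*(J_0)$, the equation $h_*+\alpha_3J+J^2/2=0$ can be solved as $A=-G^0(p,J)$ for $|p-p^*|,|J-J_0|<\rho^{10}$. The derivatives of $G^0$ at nearby points are bounded by fixed powers of $1/\rho$. At $(p^*,J_0)$ we have $\partial_pG^0=0$ and $\partial_p^2G^0=\lambda/\mu$. By \eqref{Hp}, the equation $H'+\alpha_3J+J^2/2=0$ can likewise be solved on $\cU(J_0)$ as $A=-G(w,t,J)$. On its solutions $I=I^*(J_0)+O(N^{-0.3})$. Hence $U(I)/U(I^*(J_0))$ and $\partial_AH'/\Omega$ are both $1+O(N^{-1/4})$. Taylor's formula, with $\hat p=(p-p^*)/\mu$, gives
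\begin{equation}\label{G}
G=G^0(p^*,J)+\lambda\mu\left(\tfrac12\hat p^2+\cos q+\mathcal R\right),\qquad|\mathcal R|\leq\rho^{30},
\end{equation}
and
\begin{equation}\label{om}
\omega:=\partial_JG=(\alpha_3+J)/\partial_AH'=\beta(J_0)+O(N^{-1/5}).
\end{equation}
The function $G$ is $2\pi$-periodic in $q$ and in $t$. Since $H'$ is even, $G(-q,p,-t,J)=G(q,p,t,J)$. All these properties persist if $P_1$ is changed by an even polynomial bounded by $N^{-10}$ on $\cB_1$.

Next let $|Q|\leq N$ on $\cB_1$ and $\nu\leq N^{-10}$. On the zero energy level of the full Hamiltonian, we take $t$ as the new time. The motion is then governed by the Hamiltonian $-A=G+\nu\re(F_Qe^{i\theta})+O(\cP\nu^2)$, where
\[
F_Q(w,t,J)=\sqrt J\,\frac{(I_1^LQ)\circ\Phi}{\partial_AH'}\bigg|_{A=-G}.
\]
Here $\re$ and $\im$ of analytic functions are extended holomorphically from real arguments. Shrink the widths of $\cU(J_0)$ by a factor $9/10$. On the resulting domain the equations are
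\begin{equation}\label{eq}
\dot w=X_G+O(\cP\nu),\qquad\dot\theta=\omega+O(\cP\nu),\qquad\dot J=\nu\im(F_Qe^{i\theta})+O(\cP\nu^2),
\end{equation}
and their right-hand side has a Lipschitz constant $\Gamma=\cP$. One unit of the time $t$ lasts at most $1/\rho$ units of the original time.

In the coordinates $(q,\hat p)$ and the time $s=\lambda t$, the system $\dot w=X_G$ is a perturbed pendulum. Let $w^0(s)=(4\arctan e^s,2\sech s)$ be the separatrix of the unperturbed pendulum. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{pend}
Let $|J-J_0|<N^{-5}$, $|u|,|u'|<\rho^3$ and $t_0,t_1\in\pi\Z$. The system $\dot w=X_G(w,t,J)$ has the following solutions, with values in $\{|\im q|<\rho/2,\ |\hat p|<3\}$.
\begin{itemize}
\item[(a)] A $2\pi$-periodic solution $w^*(t)$, on which $(q,\hat p)=O(\rho^{20})$.
\item[(b)] Solutions $w^\pm(t;t_0,u)$, defined for $\pm(t-t_0)\geq0$, with $q(t_0)=\pi+u$ and $(q,\hat p)=w^0(\lambda(t-t_0))+O(\rho^3)$. They satisfy
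\[
|w^+-w^*-(2\pi,0)|\leq Ce^{-\lambda|t-t_0|/2},\qquad|w^--w^*|\leq Ce^{-\lambda|t-t_0|/2}.
\]
They are unchanged when $2\pi$ is added to both $t$ and $t_0$. The map $(q,p,t)\mapsto(2\pi-q,p,2t_0-t)$ exchanges $w^+(\cdot\,;t_0,u)$ and $w^-(\cdot\,;t_0,-u)$.
\item[(c)] If $\lambda(t_1-t_0)\geq N$, a solution $w^c(t;u,u')$ on $[t_0,t_1]$ with $q(t_0)=\pi+u$, $q(t_1)=3\pi+u'$ and
\[
|w^c(t;u,u')-w^+(t;t_0,u)-w^-(t;t_1,u')+w^*(t)|\leq Ce^{-\lambda(t_1-t_0)/4}.
\]
\end{itemize}
These solutions do not depend on the choice of $J_0$. They are holomorphic in $u,u',J$ and in any parameter on which $G$ depends holomorphically, and they are real for real parameters.
\end{lemma}

For $a\in\{0,\pi\}$, let $p_a^\pm(u,J)$ be the $p$-component of $w^\pm(a;a,u)$. By symmetry, $p_a^+(u,J)=p_a^-(-u,J)$. So the two half-orbits with $u=0$ form a homoclinic solution $w_a(t)$, $t\in\R$. For $|u|<\rho^3/2$,
\begin{equation}\label{split}
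p_a^-(u,J)-p_a^+(u,J)=2S_a(J)u+O(\cP|u|^2),\qquad S_a(J):=\partial_up_a^-(0,J).
\end{equation}

\subsection{Splitting of the separatrices}\label{s34}

We use two elementary lemmas. Norms $C^m$ are taken on the cube $[-1,1]^4$.

\begin{lemma}\label{sard}
Let $0<\varrho\leq1\leq\Lambda$. Let $\Psi_1,\Psi_2:\cJ\times[-\varrho,\varrho]^2\to\R^2$ be $\Lambda$-Lipschitz in the first variable, with $\|\Psi_i(J,c)-\Psi_i(J,c')\|\geq\frac12\|c-c'\|$. Then there is $c$ such that $\|\Psi_i(J,c)\|\geq\varrho^2/(100\Lambda)$ for $i=1,2$ and all $J\in\cJ$.
\end{lemma}

\begin{proof}
Put $\delta=\varrho^2/(100\Lambda)$, and take a $(\delta/\Lambda)$-dense subset of $\cJ$ with at most $2\Lambda/\delta$ points. If $c$ fails, then $\|\Psi_i(J,c)\|\leq2\delta$ for some $i$ and some $J$ in this subset. For given $i$ and $J$, these values of $c$ form a set of diameter at most $8\delta$. So the failing values have area at most $256\Lambda\delta<4\varrho^2$.
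\end{proof}

\begin{lemma}\label{bern}
Let $\|V\|_{C^3}\leq\cP$, and let an accuracy $1/\cP$ be prescribed. Then $V$ can be approximated in $C^2$, to this accuracy, by a polynomial bounded by $\cE$ on $\cB_R$. The polynomial is real, or even, if $V$ is.
\end{lemma}

\begin{proof}
Let $V_m$ be the Bernstein polynomial of $V$ on the cube, of degree $m$ in each variable. It satisfies the classical estimate $\|V_m-V\|_{C^2}\leq Cm^{-1/2}\|V\|_{C^3}$, because its derivatives are Bernstein polynomials of difference quotients of $V$, up to factors $1+O(1/m)$. By its definition, it is bounded by $\|V\|_{C^0}(1+R)^{4m}$ on $\cB_R$ and has the stated symmetries. Take $m=\cP$.
\end{proof}

Let $\chi\geq0$ be a fixed smooth function with $\chi(-s)=\chi(s)$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $d=N^{-3}$. For $a\in\{0,\pi\}$, let $\psi_a(q,t)$ be the $2\pi$-periodic extension in both variables of
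\[
\frac1{d^2\int\chi}\ \chi\left(\frac{q-\pi}d\right)\chi\left(\frac{t-a}{d^2}\right).
\]
Let $J\in\cJ$. By Lemma \ref{pend}(b), $w_a$ comes within $d$ of $q=\pi$ only during one passage, on which $\lambda\leq\dot q\leq3\lambda$. This passage lies in $|t-a|\leq d/\lambda\leq1/N$. Consequently:
\begin{equation}\label{pass}
\parbox{0.85\textwidth}{$w_a$ avoids the support of $\psi_{a'}$ for $a'\neq a$. It meets the support of $\psi_a$ only for $|t-a|\leq d^2$, and at these times $|q-\pi|<d/2$.}
\end{equation}

\begin{proposition}\label{trans}
There is a real even polynomial $P'$, with $|P'-P_1|\leq\min\{\varepsilon/3,N^{-10}\}$ on $\cB_R$, such that after $P_1$ is replaced by $P'$ we have $\max\{|S_0(J)|,|S_\pi(J)|\}\geq1/\cE$ for all $J\in\cJ$.
\end{proposition}

\begin{proof}
Replace $P_1$ by $P_1+cV$, where $V$ is a real even polynomial. At $c=0$,
\[
\partial_cG=\widetilde V:=\frac{(I_1^LV)\circ\Phi}{\partial_AH'}\bigg|_{A=-G}.
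\]
The variational equations along $w^-=(q,p)$ give
\[
\frac d{dt}\left(\partial_uq\,\partial_cp-\partial_up\,\partial_cq\right)=-\partial_u\left[\widetilde V(w^-(t;a,u),t,J)\right].
\]
At $t=a$ the expression in parentheses equals $\partial_cp_a^-$. As $t\to-\infty$ it tends to zero. Indeed, by Lemma \ref{pend}(b) and Cauchy's inequality, $\partial_cw^-$ is bounded and the first two $u$-derivatives of $w^-$ are $O(\cP e^{-\lambda|t-a|/2})$. Hence
\[
\partial_cS_a(J)|_{c=0}=\ell_a(V):=-\int_{-\infty}^a\partial_u^2\left[\widetilde V(w^-(t;a,u),t,J)\right]_{u=0}dt .
\]
The right-hand side makes sense for every $V$ of class $C^2$, and $|\ell_a(V)|\leq\cP\|V\|_{C^2}$.

There are smooth even functions $V_0,V_\pi$, with $C^3$ norms at most $\cP$, such that $\widetilde V_a=-(q-\pi)^2\psi_a$ for $0\leq q\leq2\pi$. To obtain them, multiply this expression by $\partial_AH'$ and by a cutoff in the actions on the scale $\rho^3$ around $I^*(\cJ)$, compose with $\Phi^{-1}$, and divide by $I_1^L$. For $|t-a|\leq d^2$ and $|u|<\rho^3$, the $q$-component of $w^-$ is $\pi+u+O(d^2)$. So $\partial_u^2(q-\pi)^2=2+o(1)$ at $u=0$. Together with \eqref{pass}, this shows that the matrix $(\ell_a(V_{a'}))$ is $\mathrm{Id}+o(1)$, uniformly in $J\in\cJ$.

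By Lemma \ref{bern}, we may replace $V_0,V_\pi$ by real even polynomials bounded by $\cE$ on $\cB_R$, keeping this matrix within $1/4$ of the identity. Let $\Psi(J,c)$ be the value of $(S_0,S_\pi)$ for $P_1+c_0V_0+c_\pi V_\pi$. For complex $c$ with $|c|<1/\cE$, the perturbation is at most $\min\{\varepsilon/3,N^{-10}\}$ on $\cB_R$. So $\Psi$ is holomorphic and bounded by $\cP$ for such $c$ and for $|J-J_0|<N^{-5}$. By Cauchy's inequality, on a smaller square of half-side $\varrho=1/\cE$ the map $\Psi$ is $\cP$-Lipschitz in $J$ and $\|\partial_c\Psi-\mathrm{Id}\|\leq1/2$. We conclude by Lemma \ref{sard} with $\Psi_1=\Psi_2=\Psi$.
\end{proof}

From now on $H'$, $G$ and the objects of Lemma \ref{pend} are those associated with $P'$.

\subsection{Choice of the coupling}\label{s35}

Let $\beta^*(J)$ be the mean value of $\omega(w^*(t),t,J)$ over a period. By \eqref{beta} and \eqref{om},
\begin{equation}\label{betastar}
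\dist(2\beta^*(J),\Z)\geq\rho^2 .
\end{equation}
So the equation $\partial_tb+i\omega(w^*,t,J)b=F_Q(w^*,t,J)$ has a unique $2\pi$-periodic solution $b(t,J)$, and $|b|\leq C\rho^{-2}\sup_t|F_Q(w^*,t,J)|$. The function
\[
\widetilde F_Q(w,t,J)=F_Q(w,t,J)-\partial_tb(t,J)-i\omega(w,t,J)b(t,J)
\]
vanishes at $w=w^*(t)$, and it is $2\pi$-periodic in $q$. We can therefore define
\[
M_a(J;Q)=\int_\R\widetilde F_Q(w_a(t),t,J)\exp\left(i\int_a^t\omega(w_a(t'),t',J)\,dt'\right)dt .
\]
For $J\in\cJ$ this is a complex-linear form on the functions $Q$ of class $C^1$, and $|M_a(J;Q)|\leq\cP\|Q\|_{C^1}$.

For complex $J$ with $|J-J_0|<N^{-8}$, Cauchy's inequality gives $|\im\omega(w_a(t),t,J)|\leq CKN^{-3}\leq\lambda/4$. So if $Q$ is a polynomial, $M_a(\cdot\,;Q)$ is holomorphic on this disc and bounded by $\cP\sup_{\cB_1}|Q|$. Its Lipschitz constant on $\cJ$ satisfies a bound of the same form.

\begin{proposition}\label{kick}
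There is a polynomial $Q'$, with $|Q'-Q|\leq\min\{\varepsilon/3,1\}$ on $\cB_R$, such that $|M_a(J;Q')|\geq1/\cE$ for $a\in\{0,\pi\}$ and all $J\in\cJ$.
\end{proposition}

\begin{proof}
The relation $H'+\alpha_3J+J^2/2=0$ makes $J$ a smooth function of $(z_1,z_2)$. So, as in the previous proof, there is a smooth $Q_1$ with $\|Q_1\|_{C^3}\leq\cP$ and $F_{Q_1}=\psi_0+\psi_\pi$. For this function $b=0$. Since $|\omega|\leq CK$, \eqref{pass} gives $M_a(J;Q_1)=1+o(1)$. By Lemma \ref{bern}, we may replace $Q_1$ by a polynomial bounded by $\cE$ on $\cB_R$ for which $|M_a(J;Q_1)-1|\leq1/2$.

Now apply Lemma \ref{sard} to the two maps
\[
(J,c)\mapsto M_a(J;Q)+cM_a(J;Q_1),\qquad c\in\C=\R^2,
\]
with $\varrho=1/\cE$ and $\Lambda=\cP$. Take $Q'=Q+cQ_1$.
\end{proof}

We write $M_a(J)=M_a(J;Q')$ and $\widetilde F=\widetilde F_{Q'}$. Fix $\delta=1/\cE$, with $\delta\leq e^{-N}$, such that on $\cJ$
\[
\max_a|S_a(J)|\geq\delta,\qquad\min_a|M_a(J)|\geq\delta .
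\]
Note that $\cP\delta=o(1)$ for each of our bounds $\cP$. Finally, put
\[
T_0=16N^2\log(1/\delta),\qquad\delta_1=\delta^5e^{-3\Gamma T_0},\qquad\nu=\delta_1^2 .
\]
Then $T_0\leq\cP$, $e^{-\lambda T_0/4}\leq\delta^4$ and $1/\cE\leq\nu<r^3$.

\subsection{One step of the construction}\label{s36}

We follow small holomorphic discs of initial conditions. In this way Schwarz's lemma replaces estimates on derivatives.

\begin{definition}
Let $t_0\in\pi\Z$, and let $a\in\{0,\pi\}$ be congruent to $t_0$ modulo $2\pi$. An \emph{admissible disc at time $t_0$} is a holomorphic map
\[
u\mapsto(q,p,J,\theta)=(\pi+u,\,p(u),\,J(u),\,\theta(u)),\qquad|u|<\delta^2,
\]
which is real for real $u$, has \emph{level} $J_0:=J(0)\in\cJ$, and satisfies:
\begin{itemize}
\item[(i)] $|S_a(J_0)|\geq\delta/2$ and $|p(u)-p_a^-(u,J_0)|\leq\delta^3/100$;
\item[(ii)] $|J(u)-J_0|\leq\delta_1$ and $|\theta(u)-\theta(0)|\leq1/10$;
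\item[(iii)] $\im(M_a(J_0)e^{i\theta(0)})\geq|M_a(J_0)|/3$.
\end{itemize}
\end{definition}

\begin{proposition}\label{step}
Take an admissible disc at time $t_0$, of level $J_0\in[1.1J_-,9J_-]$. There are $t_1\in\pi\Z$ with $T_0\leq t_1-t_0\leq2T_0$, and a real holomorphic map $\varphi$ of $\{|u|<\delta^2\}$ into itself, with the following properties.

The flow of \eqref{eq} from $t_0$ to $t_1$ takes the points of parameter $\varphi(u)$ to an admissible disc at time $t_1$, after $2\pi$ is subtracted from $q$. Along these orbits $|J-J_0|\leq\delta_1/2$, and $w$ is within $\cP\delta^2$ of the solution $w^c(t;0,0)$ for $J=J_0$.
\end{proposition}

\begin{proof}
All the objects of Lemma \ref{pend} are taken at $J=J_0$. Choose $a'$ with $|S_{a'}(J_0)|\geq\delta$.

\emph{Choice of $t_1$.} Let $t_1\in a'+2\pi\Z$ with $T_0\leq t_1-t_0\leq2T_0$, and put
\[
\Theta(t_1)=\theta(0)+\int_{t_0}^{t_1}\omega(w^c(t;0,0),t,J_0)\,dt .
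\]
By Lemma \ref{pend}, $w^c$ is $O(\delta^4)$-close to $w^+$ on the first half of $[t_0,t_1]$, and to $w^-+(2\pi,0)$ on the second half. The integrals of $\omega(w^\pm)-\omega(w^*)$ over the half-lines converge exponentially. Hence
\[
\Theta(t_1)=\Theta_0+\beta^*(J_0)(t_1-t_0)+o(1),
\]
with $\Theta_0$ independent of $t_1$. By \eqref{betastar}, one of $\beta^*$ and $2\beta^*$ is at a distance between $\rho^2/2$ and $1/3$ from $\Z$. As there are more than $10\rho^{-2}$ consecutive choices for $t_1$, the angle $\Theta_0+\beta^*(t_1-t_0)$ visits every closed arc of length $2\pi/3$. So we can fix $t_1$ such that
\begin{equation}\label{phase}
\im\left(M_{a'}(J_0)e^{i\Theta(t_1)}\right)\geq\left(\tfrac12-o(1)\right)|M_{a'}(J_0)| .
\end{equation}

\emph{The frozen system.} Let $p^c(u,u')$ be the $p$-component of $w^c(t_0;u,u')$. By Lemma \ref{pend}, $p^c(u,u')=p_a^+(u,J_0)+O(\delta^4)$. By (i) and \eqref{split}, for $|u|<\delta^2$ and $|u'|<2\delta^2$,
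\[
|p(u)-p^c(u,u')-2S_a(J_0)u|\leq\delta^3/100+\cP\delta^4\leq\delta^3/50 .
\]
On the circle $|u|=\delta^2/10$ we have $|2S_a(J_0)u|\geq\delta^3/10$. By Rouch\'e's theorem, the equation $p(u)=p^c(u,u')$ has exactly one solution $u=\varphi_0(u')$ inside this circle. The map $\varphi_0$ is holomorphic and real.

Thus, for $\nu=0$ and $J=J_0$, the solution starting at the point of parameter $\varphi_0(u')$ has $w=w^c(t;\varphi_0(u'),u')$. By Cauchy's inequality this is $w^c(t;0,0)+O(\cP\delta^2)$. By (ii) and Schwarz's lemma,
\begin{equation}\label{schwarz}
|J(\varphi_0(u'))-J_0|\leq\delta_1/10,\qquad|\theta(\varphi_0(u'))-\theta(0)|\leq1/100 .
\end{equation}
Hence, along this frozen solution, $|\im\theta|\leq1/100+o(1)$, and at time $t_1$ we have $|\theta-\Theta(t_1)|\leq1/100+o(1)$. In particular, the frozen solution stays at distance at least $1/\cP$ from the boundary of the domain of \eqref{eq}.

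\emph{The true system.} By Gronwall's inequality, the solution of \eqref{eq} starting at the point of parameter $\varphi_0(u')$ exists on $[t_0,t_1]$. It differs from the frozen solution by at most $(\delta_1+\cP\nu)e^{2\Gamma T_0}\leq\delta^5$. Its final $q$-coordinate is therefore a holomorphic function $3\pi+u'+O(\delta^5)$ of $u'$. By Rouch\'e's theorem, for $|u|<\delta^2$ this function takes the value $3\pi+u$ at a unique point $u'=\varphi_1(u)=u+O(\delta^5)$. The map $\varphi_1$ is holomorphic and real. Put $\varphi=\varphi_0\circ\varphi_1$.

It remains to check that the new disc is admissible. By \eqref{eq} and \eqref{schwarz}, $|J-J_0|\leq\delta_1/10+\cP\nu\leq\delta_1/2$ along the orbits. The final angles are within $1/100+o(1)$ of $\Theta(t_1)$. This gives (ii), and shows that the new level $J_1$ satisfies $|J_1-J_0|\leq\delta_1/2$.

The functions $S_{a'}$, $M_{a'}$ and $p^-_{a'}$ are $\cP$-Lipschitz. So $|S_{a'}(J_1)|\geq\delta/2$, and (iii) follows from \eqref{phase}. Finally, by Lemma \ref{pend}(c), the final momentum is
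\[
p_{a'}^-(\varphi_1(u),J_0)+O(\delta^4)=p_{a'}^-(u,J_1)+O(\delta^4),
\]
which completes the proof of (i).
\end{proof}

\subsection{Proof of the upper bound}\label{s37}

\begin{proof}[Proof of Proposition \ref{scale}]
Property (1) holds by construction. Let $J_0=3J_-/2$, and choose $a$ with $|S_a(J_0)|\geq\delta$. Take $t_0=a$, $p(u)=p_a^-(u,J_0)$, $J(u)=J_0$, and a constant $\theta(u)$ satisfying (iii). This is an admissible disc. Apply Proposition \ref{step} repeatedly, for as long as the level stays in $[1.1J_-,9J_-]$. We obtain discs at times $t_i\equiv a_i$ modulo $2\pi$, with levels $J_i$.

Consider the real orbit through the center of the $m$-th disc. For $i\leq m$, it passes through a real point of the $i$-th disc at time $t_i$. Let $s_i=(t_i+t_{i+1})/2$, and let $1\leq i\leq m-1$. By Proposition \ref{step} and Lemma \ref{pend}, the following holds on $[s_{i-1},s_i]$:
\begin{itemize}
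\item $|J-J_i|\leq\delta_1$;
\item $w$ is within $\cP\delta^2$ of the homoclinic solution $w_{a_i}$ for $J=J_i$, translated in time by $t_i-a_i$ (with $q$ taken modulo $2\pi$);
\item consequently, $\theta(t)-\theta(t_i)$ is within $\cP\delta^2$ of the integral of $\omega$ from $t_i$ to $t$ along this homoclinic solution.
\end{itemize}
Put $Y=J-\nu\im(b(t,J)e^{i\theta})$. Then $Y=J+O(\cP\nu)$, and \eqref{eq} gives
\[
\dot Y=\nu\im\left(\widetilde F(w,t,J)e^{i\theta}\right)+O(\cP\nu^2).
\]
We integrate over $[s_{i-1},s_i]$. The omitted tails of the integral defining $M_{a_i}$ are $O(\cP\delta^4)$. Using (ii) and (iii), we get
\[
Y(s_i)-Y(s_{i-1})=\nu\left[\im\left(M_{a_i}(J_i)e^{i\theta(t_i)}\right)+O(\cP\delta^2)\right]\geq\nu\delta\left(\tfrac13-\tfrac1{10}-o(1)\right)\geq\nu\delta/5 .
\]
Summing over $i$,
\[
J_m\geq\tfrac32J_-+(m-1)\nu\delta/5-\cP\nu .
\]
So the levels never fall below $1.1J_-$, and $J_m>9J_-$ for some $m\leq\cE$. The corresponding orbit segment lasts, in the original time, at most
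\[
2mT_0/\rho\leq\cE\leq\exp(r^{-C_0K}).
\]
Along it, $I$ is within $\rho^3$ of $I^*(J)$. So in the original coordinates $\|z\|^2$ is within two percent of $2\bar eJ$. At the start $\|z\|^2<3.1\,\bar eJ_-<r^2$, and at the end $\|z\|^2>17\,\bar eJ_->4r^2$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $n=3$, apply Proposition \ref{scale} with $P=Q=0$, $R=i$ and $\varepsilon=1/i$, for $i=1,2,\dots$. The resulting Hamiltonians $H^{P',Q'}_\nu$ have the required properties, since $2L>K_0$.

Let $n\geq4$. Start from $P=Q=0$. At step $i$, apply Proposition \ref{scale} to the current polynomials, with $R=i$, a tolerance $\varepsilon_i\leq2^{-i}$, and an index $j_i>j_{i-1}$. This gives new polynomials, numbers $r_i$ and $\nu_i$, and an orbit segment. The segment has finite duration and lies in $B_{1/2}$, and the inequalities in (2) are strict. So, for the same $\nu_i$ and the same duration, these inequalities persist under all changes of the polynomials that are small enough on $\cB_1$. We choose the later tolerances so that their sum is that small.

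The polynomials then converge, uniformly on every ball, to entire functions $P$ and $Q$. Put
\[
H=h(I_1,\dots,I_n)+I_1^L\left(P(z_1,z_2)+I_4\re\left(\xi_3Q(z_1,z_2)\right)\right).
\]
This is a real entire Hamiltonian, and $H=h(I)+O(\|z\|^{2L})$. The actions $I_4,\dots,I_n$ are first integrals. On the set where $I_4=\nu_i$ and $I_5=\dots=I_n=0$, the variables $(z_1,z_2,z_3)$ follow the flow of $H^{P,Q}_{\nu_i}$. Since $2\nu_i<r_i^2$, we obtain $T_H(r_i)\leq\exp(r_i^{-C_0|k^{j_i}|})$ for every $i$.
\end{proof}

\appendix

\section{Solutions of the forced pendulum}\label{app}

We prove Lemma \ref{pend} by solving boundary value problems near the separatrix. This is a standard way of constructing multibump orbits, see for instance \cite{BB02}. We give the details because we need constants that are uniform in the frequency of the forcing.

\subsection{A linear estimate}

Let $\mathcal I$ be $\R$, $[0,\infty)$, or $[0,S]$ with $S\geq1$. Put $Z(s)=1-2\sech^2\dist(s,\partial\mathcal I)$, with $Z=1$ when $\mathcal I=\R$.

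\begin{lemma}\label{lin}
Let $f=(f_1,f_2)$ be bounded and continuous on $\mathcal I$. The system
\[
v_1'=v_2+f_1,\qquad v_2'=Zv_1+f_2,
\]
with $v_1$ prescribed on $\partial\mathcal I$, has a unique bounded solution. Its sup norm is at most an absolute constant times the sum of $\sup|f|$ and the moduli of the boundary values. For $\mathcal I=[0,\infty)$, the same holds for the norm $\sup e^{s/2}|\cdot|$.
\end{lemma}

\begin{proof}
We exhibit solutions $\phi_\pm$ of $\phi''=Z\phi$ with $|\phi_\pm|+|\phi_\pm'|\leq Ce^{\pm s}$ and Wronskian at least $1/C$. The solution $\phi_+$ will vanish at the left endpoint, and $\phi_-$ at the right endpoint, whenever these are finite.

On $\R$, take $\phi_\pm=e^{\pm s}$. On $[0,\infty)$, take $\phi_+=\sinh s+s\sech s$ and $\phi_-=\sech s$; their Wronskian is $2$. On $[0,S]$, let $\phi_+$ be the solution given by the same formula on $[0,S/2]$, and put $\phi_-(s)=e^{-S}\phi_+(S-s)$. The growth bounds follow from Gronwall's inequality, since $\int|Z-1|\leq4$. The Wronskian, computed at $S/2$, is $2e^{-S}\phi_+(S/2)\phi_+'(S/2)\geq1/C$.

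Variation of constants solves the problem with zero boundary values, by a kernel bounded by $Ce^{-|s-s'|}$. The boundary values are matched by multiples of $\phi_-/\phi_-(0)$ and $\phi_+/\phi_+(S)$. Here $\phi_-(0)$ is half the Wronskian, and on $[0,S]$ it equals $e^{-S}\phi_+(S)$. The estimates follow, and uniqueness holds because the Wronskian is non-zero.
\end{proof}

\subsection{Proof of Lemma \ref{pend}}

We work in the coordinates $(q,\hat p)$, still denoted by $w$, and in the time $s=\lambda(t-t_0)$. By \eqref{G} and Cauchy's inequality, on $\{|\im q|<\rho/2,\ |\hat p|<3\}$ the vector field $X(w,s)$ differs from $X^0(w)=(\hat p,\sin q)$ by $O(\rho^{28})$, together with its Jacobian in $w$.

In each case we have an approximate solution $\tilde w$ on an interval $\mathcal I$, along which $\im q=O(\rho^3)$ and $\cos q=Z+O(\rho^3)$. Writing $w=\tilde w+v$ gives the system of Lemma \ref{lin}, with
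\[
f=X(\tilde w,s)-\tilde w'+\mathcal Q(v,s).
\]
Here $\mathcal Q(0,s)=0$, and $\mathcal Q(\cdot,s)$ is $O(\rho^2)$-Lipschitz on $|v|\leq\rho^2$. Suppose that the \emph{defects}, namely $X(\tilde w,s)-\tilde w'$ and the errors in the boundary values, are $O(\rho^3)$ in one of the norms of Lemma \ref{lin}. The contraction principle then gives a solution $v$ whose norm is at most $C$ times that of the defects. It is the only solution with $\sup|v|\leq\rho^2$. It is holomorphic in the parameters, and real when they are real.

\emph{(a)} Take $\mathcal I=\R$ and $\tilde w=0$. The defect is $O(\rho^{28})$. By uniqueness, the solution $w^*$ is periodic and invariant under $(q,p,t)\mapsto(-q,p,-t)$.

\emph{(b)} Take $\mathcal I=[0,\infty)$ and $\tilde w=w^0+w^*$. Along $w^0$ we have $\cos q=1-2\sech^2s$. The defect in the equation is
\[
X(w^0+w^*,s)-X^0(w^0)-X(w^*,s).
\]
As a function of the point $w^0$, this vanishes at $(2\pi,0)$ and has derivative $O(\rho^{20})$. So it is $O(\rho^{20}e^{-s})$. The boundary defect is $O(\rho^3)$. Using the weighted norm, we get $w^+=w^0+w^*+O(\rho^3e^{-s/2})$. We define $w^-$ by reflection. Invariance under translation by $2\pi$ follows from uniqueness.

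\emph{(c)} Take $\mathcal I=[0,S]$ with $S=\lambda(t_1-t_0)\geq N$, and $\tilde w=w^++w^--w^*$. This function is $O(\rho^3)$-close to $w^0(s)+w^0(s-S)$, so $\cos q=Z+O(\rho^3)$ along it. Since $X$ is Lipschitz and $2\pi$-periodic in $q$, the defect
\[
X(\tilde w,s)-X(w^+,s)-X(w^-,s)+X(w^*,s)
\]
is at most $C\min\{|w^+-w^*-(2\pi,0)|,\ |w^--w^*|\}\leq Ce^{-S/4}$. The boundary defects are $O(e^{-S/2})$. This gives $w^c$.

Since $\mu\leq1$, the estimates in (b) and (c) also hold in the coordinates $(q,p)$. Finally, replacing $J_0$ by a point within $2N^{-5}$ of it changes $p^*$ by $O(\mu/N)$, and changes $\lambda$ and $\mu$ by factors $1+O(1/N)$. The approximate solutions therefore move by $O(\rho^3)$ at most, and by uniqueness the exact solutions are unchanged. \qed

\end{document}
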